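# Curves and exterior products of zero-cycles on very general abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a very general complex abelian variety of dimension $g$. We prove that every curve on $A$ has geometric genus at least $2^{g/2}$; the best previous bound was quadratic in $g$. We also prove that exterior products of zero-cycles $[x]-[0]$ on $A$ are nonzero in a wide range, with no genericity assumption on the points. The same method gives a quadratic lower bound for the gonality of curves on $A$; the best previous bound was linear.

## 1. Introduction

Kerr [Ke], extending Rosenschon and Saito [RS], proves that an exterior product of zero-cycles is nonzero when its factors supply enough independent transcendental parameters. In geometric applications the points are given to us and need not be generic. The underlying problem is to understand which rational equivalences exist, and which curves are available to produce them. We study this problem for very general abelian varieties.

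**Conventions.** Chow groups have rational coefficients. We write $\langle x\rangle=[x]-[0]$, and $*$ for the Pontryagin product. For $\lambda\in\mathbb Z^n$ and $b\in A^n$, put $\lambda(b)=\sum\lambda_ab_a$.

Let $\mathcal A_g$ be the moduli space of principally polarized abelian varieties with level $4$ structure. Let $\mathcal X_g^n$ be the $n$-th fibre power of its universal family. A complex tuple $(A,b_1,\dots,b_n)$ is **generic** if its moduli point lies on no proper subvariety of $\mathcal X_g^n$ defined over $\overline{\mathbb Q}$.

Very general tuples are generic, and any two generic tuples are conjugate under $\operatorname{Aut}(\mathbb C)$. For a generic tuple, $A$ is simple and Hodge generic, $\operatorname{End}A=\mathbb Z$, and the $b_a$ are linearly independent.

### Previous results

The following are the best results I know for generic $A$ of dimension $g$. The literature is cited from memory.

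- **Genus.** Pirola [Pi2] proved that for $g\ge4$ every curve on $A$ has geometric genus greater than $g(g-1)/2$. Intersecting translates of the theta divisor gives curves of genus at most $1+(g-1)g!/2$.
- **Products.** Bloch [Bl] proved that $\langle x\rangle^{*(g+1)}=0$. Voisin [Vo] proved that $\{x:\langle x\rangle^{*k}=0\}$ is countable if $g\ge2k-1$. I recall a recent preprint of hers showing that for $k=2$ and $g\ge4$ this set consists of torsion points.
- **Gonality.** After work of Pirola [Pi1], Alzati–Pirola and Voisin [Vo], Martin [Ma] proved the lower bound $\lceil 2g/3+1\rceil$. For the degree of irrationality, [CMNP] gives $(3g+1)/2$.

### New results

**Theorem A.** *Every curve on a generic abelian variety of dimension $g\ge2$ has geometric genus at least $2^{g/2}$.*

*More precisely, let $g\geq4$ and let $(A,b_1,\dots,b_n)$ be generic. An irreducible curve on $A$ containing $s\ge1$ points of $\sum\mathbb Zb_a$ has geometric genus at least $2^{g/2}\sqrt s$.*

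Thus $A$ is not a quotient of any Jacobian of dimension less than $2^{g/2}$.

**Theorem B.** *Let $A$ be generic of dimension $g$, and let $x_1,\dots,x_r\in A$ generate a group of rank $n$. Suppose the list $x_1,\dots,x_r$ can be partitioned into $k<g$ linearly independent sublists, and that $nk\le\binom{g-k+1}2$. Then*
$$\langle x_1\rangle\times\dots\times\langle x_r\rangle\ne0\quad\text{in }CH_0(A^r).$$
*Moreover, $\langle x\rangle^{*k}\neq0$ for every nontorsion $x\in A$ whenever $1\le k<g$ and $k\le\binom{g-k+1}2$.*

For example, any $\binom g2$ linearly independent points have nonzero exterior product. The last assertion covers all $k\le g-\sqrt{2g}$, which is asymptotically optimal by Bloch's theorem.

**Theorem C.** *Let $A$ be generic of dimension $g\ge3$. If $d<\frac14(g-1)(g-2)+1$, every class in $CH_0(A)$ contains at most countably many effective cycles of degree $d$. Hence the gonality of every curve on $A$, and the degree of irrationality of $A$, are at least*
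$$\frac{(g-1)(g-2)}4+1.$$

Theorem A improves on Pirola's bound for $g\ge13$, and Theorem C improves on Martin's for $g\ge6$. By isogeny, the genus and gonality bounds hold for very general abelian varieties of every polarization type.

### Methods and credit

For Theorem A, we degenerate $A$ to an extension of an abelian variety $B$ by $\mathbb C^*$. Either the curve breaks into many curves on $B$, or the number of prescribed points through which it passes nearly doubles. Both outcomes produce exponential growth. The decomposition used is that of Brugallé and Mikhalkin's floor diagrams [BM]. I was also influenced by the use of degenerations and graphs in [EGFS].

Theorems B and C use spreads and holomorphic forms, as in [Ke], and the specialization to products of Pirola and Voisin. The new step shows that this specialization turns *arbitrary* independent points into *general* points of a fixed abelian variety. Using Ax–Schanuel to prove that a map has maximal rank follows André, Corvaja and Zannier [ACZ].

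## 2. The doubling inequality

For $g,s\ge1$, let $h(g,s)$ be the least geometric genus of an irreducible curve $C\subset A$ containing at least $s$ points of $\sum\mathbb Zb_a$. The minimum is taken over all $n\ge0$ and all generic tuples $(A,b_1,\dots,b_n)$ with $\dim A=g$. By translation, $h(g,1)$ is the least genus of any curve on a generic $A$.

**Proposition 1.** *Let $g\ge2$ and $s\ge1$. Then*
$$h(g,s)\ge s/2+1.\tag{1}$$
*Moreover, there are integers $c\ge1$ and $s_1,\dots,s_c\ge1$ such that*
$$\sum_{i=1}^c s_i\ge\max(2,\,2s-c)\tag{2}$$
*and*
$$h(g,s)\ge1+\sum_{i=1}^c h(g-1,s_i).\tag{3}$$

*Proof.* Put $h=h(g,s)$. Choose $n$ and a set $\Sigma\subset\mathbb Z^n$ of size $s$ realizing the minimum. By conjugation, every generic tuple $(A,b)$ carries an irreducible curve of geometric genus $h$ through the points $\lambda(b)$, $\lambda\in\Sigma$.

**Step 1. The degeneration.** Take $\tau'$ in the Siegel space $\mathbb H_{g-1}$ and $\mu\in\mathbb C^{g-1}$. Let $B$ be the abelian variety with period matrix $\tau'$, and let $u\in B$ be the image of $\mu$. Put
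$$G=(\mathbb C^{g-1}\times\mathbb C^*)\big/\{(m+\tau'm',\,e^{2\pi \mathrm i\,\mu\cdot m'}):m,m'\in\mathbb Z^{g-1}\}.$$
This is the complement of the zero section in a flat line bundle $L$ on $B$. Denote the $\mathbb C^*$-coordinate by $w$. For small $t\neq0$, the quotient $A_t=G/(\mu,t)^{\mathbb Z}$ is the principally polarized abelian variety with period matrix
$$\begin{pmatrix}\tau'&\mu\\ \mu^{\mathsf T}&(\log t)/2\pi \mathrm i\end{pmatrix}.$$

We use Mumford's standard rank one degeneration of this family over a small disc $\Delta$ [Mu2, §1]. Enlarge $G\times\Delta^*$ to a manifold $\widetilde P$ by adding, locally over $B$, the charts with coordinates
$$(wt^{-j},\ t^{j+1}w^{-1}),\qquad j\in\mathbb Z.$$
Translation by $(\mu,t)$ extends to an automorphism $T$ of $\widetilde P$, which generates a free and properly discontinuous action. The quotient $P=\widetilde P/T^{\mathbb Z}$ is projective over $\Delta$, with fibre $A_t$ for $t\ne0$.

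Two properties are visible in the charts.

- The projection $G\to B$ extends to a holomorphic map $\psi:\widetilde P\to B$, with $\psi\circ T=\psi+u$.
- The coordinate $w$ defines a meromorphic section of $\psi^*L$ without zeros or poles over $\Delta^*$. In flat local trivializations, $T^*w$ is a nonzero constant times $tw$.

**Step 2. The marked points.** Choose $\theta\in\mathbb Q^n$ such that the numbers $\lambda\cdot\theta$, $\lambda\in\Sigma$, are distinct modulo $\mathbb Z$. Let $q$ be a common denominator of the $\theta_a$, and put $t=r^q$. For $(z_a,w_a)\in\mathbb C^{g-1}\times\mathbb C^*$, define
$$b_a(r)=(z_a,\ r^{q\theta_a}w_a)\in A_t,$$
and let $\beta_a\in B$ be the image of $z_a$.

The parameters $(\tau',\mu,z_a,w_a,r)$ give, locally, open maps to $\mathcal X_g^n$ and to $\mathcal X_{g-1}^{n+1}$. By Baire's theorem we can choose them so that both
$$(A_t,b_1(r),\dots,b_n(r))\quad\text{and}\quad(B,\beta_1,\dots,\beta_n,u)$$
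are generic. Fix all parameters except $r$. By the identity theorem, the first tuple is then generic for all but countably many small $r$. The charts show that each $\lambda(b(r))$ extends holomorphically to $r=0$ as a map into $\widetilde P$.

**Step 3. The limit curve.** Embed $P$ in $\mathbb P^M\times\Delta$. For uncountably many $r$, our genus $h$ curves have the same degree $\delta>0$.

Consider the pairs consisting of a parameter $r$ and a stable map into the fibre $P_t$ that sends its $s$ marked points to the $\lambda(b(r))$. These pairs form a closed analytic subset of the product of $\overline M_{h,s}(\mathbb P^M,\delta)$ with the $r$-disc. Some irreducible component contains maps with smooth source for uncountably many $r$. By properness it surjects onto the disc. Choose an arc in it, centred over $r=0$, whose general point has smooth source and $r\neq0$.

After semistable reduction we obtain:

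- a disc $D$ with coordinate $\rho$, mapping to the $r$-disc, with $t=\rho^e$;
- a smooth surface $\mathcal C$, proper over $D$, whose fibres over $\rho\ne0$ are smooth connected curves of genus $h$, and whose central fibre $C_0$ is reduced and nodal with smooth components;
- a holomorphic map $\mathcal C\to P$ over $\Delta$, nonconstant on fibres;
- sections $p_\lambda$ of $\mathcal C\to D$ mapping to $\lambda(b(r))$.

Let $\widetilde{\mathcal C}=\mathcal C\times_P\widetilde P$, with central fibre $\widetilde C_0$. We keep the names $T,\psi,w$ on $\widetilde{\mathcal C}$.

For very general $\rho$, the variety $A_t$ is simple. Hence the image of $H_1(C_\rho,\mathbb Z)$ in $H_1(A_t,\mathbb Z)$ has finite index, and the covering $\widetilde{\mathcal C}\to\mathcal C$ has nonzero monodromy. Since $\mathcal C$ retracts onto $C_0$, we conclude:
$$\text{every connected component of }\widetilde C_0\text{ is preserved by some }T^j,\ j\neq0.\tag{4}$$

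**Step 4. Heights.** For an irreducible component $Y$ of $\widetilde C_0$, define
$$\operatorname{ht}(Y)=\tfrac1e\operatorname{ord}_Y(w).$$
Then $\operatorname{ht}(TY)=\operatorname{ht}(Y)+1$. So $T^{\mathbb Z}$ permutes the components freely, and each maps isomorphically onto a component of $C_0$.

Since $L$ is flat, $\operatorname{div}(w)\cdot Y=0$. We also have $\widetilde C_0\cdot Y=0$. Together these say that height is harmonic:
$$\sum_{Y'\neq Y}(Y\cdot Y')\bigl(\operatorname{ht}(Y')-\operatorname{ht}(Y)\bigr)=0.\tag{5}$$

The formula for $b_a(r)$ lifts each $p_\lambda$ to a section of $\widetilde{\mathcal C}$. This section meets $\widetilde C_0$ transversally at a smooth point, lying on a component $Y_\lambda$. The value of $\psi$ at that point is $\lambda(\beta)$. Restricting $w$ to the section gives
$$\operatorname{ht}(Y_\lambda)=\lambda\cdot\theta.\tag{6}$$

**Step 5. Floors and elevators.** Call an irreducible component of $\widetilde C_0$ a *floor* if $\psi$ is nonconstant on it. Call a connected component of the union of the remaining components an *elevator*.

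The map $\psi$ is constant on each elevator $Z$. Since $u$ is nontorsion, the elevators $T^jZ$ are pairwise disjoint. Hence $Z$ injects into $C_0$ and has finitely many components. By (4), $Z$ meets a floor. In particular, floors exist.

We need the following maximum principle.

$(*)$ *If an elevator $Z$ meets only one floor $F$, every component of $Z$ has height $\operatorname{ht}(F)$.*

Suppose the maximum height on $Z$ exceeded $\operatorname{ht}(F)$. By (5), all neighbours of a component attaining the maximum would have that same height, so they would lie in $Z$. By connectedness no component of $Z$ could meet $F$, a contradiction. The same argument applies to the minimum.

Let $F_1,\dots,F_c$ represent the $T^{\mathbb Z}$-orbits of floors. Call $\lambda\in\Sigma$ *exceptional* if $\lambda\cdot\theta\equiv\operatorname{ht}(F_i)\pmod{\mathbb Z}$ for some $i$. By the choice of $\theta$, at most $c$ elements are exceptional.

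For every $\lambda$, the component $Y_\lambda$ is a floor or lies in an elevator. In both cases some floor $F$ satisfies $\lambda(\beta)\in\psi(F)$.

If $\lambda$ is not exceptional, (6) shows that $Y_\lambda$ lies in an elevator $Z_\lambda$. By $(*)$, this elevator meets at least two floors. So at least **two** distinct floors $F$ satisfy $\lambda(\beta)\in\psi(F)$.

**Step 6. Counting points.** Select one such floor for each exceptional $\lambda$, and two for each other $\lambda$. This gives at least $2s-c$ distinct pairs $(\lambda,F)$. Let $s_i'$ be the number of pairs with $F$ in the orbit of $F_i$.

A pair $(\lambda,T^jF_i)$ gives a point
$$\lambda(\beta)-ju\in\psi(F_i).$$
For fixed $i$ these points are distinct, because $\beta_1,\dots,\beta_n,u$ are linearly independent. Put $s_i=\max(1,s_i')$. Since $(B,\beta,u)$ is generic,
$$\operatorname{genus}(F_i)\ge h(g-1,s_i).\tag{7}$$

Suppose $c=1$. By (4), a chain of components joins $F_1$ to another floor. Take a shortest such chain, ending at $T^jF_1$ with $j\neq0$. The map $\psi$ is constant along its intermediate components, so $\psi(F_1)$ meets $\psi(F_1)+ju$. Hence a translate of $\psi(F_1)$ contains both $0$ and $ju$. We may therefore replace $s_1$ by $\max(2,s_1)$ in (7). Now (2) holds in all cases.

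**Step 7. Counting genus.** Let $\Gamma$ be the dual graph of $C_0$, and let $\ell$ be its first Betti number. The covering $\widetilde C_0\to C_0$ is nontrivial, but it is trivial over each irreducible component. So $\ell\ge1$. The genus formula for nodal curves gives
$$h\ge\ell+\sum_i\operatorname{genus}(F_i).$$
Together with (7), this proves (3).

For (1), contract the image of each elevator in $\Gamma$ to a single vertex, and let $v$ be the number of these vertices. The resulting connected graph has $c+v$ vertices. Every elevator vertex has an edge to a floor vertex.

The elevators $Z_\lambda$ for nonexceptional $\lambda$ have distinct images, since the points $\lambda(\beta)$ are distinct modulo $\mathbb Zu$. Each of them has at least two edges to floor vertices. There are thus at least $v+s-c$ edges, so $\ell\ge s-2c+1$. Every floor has positive genus, whence
$$h\ge c+\max(1,\,s-2c+1)\ge s/2+1.\qquad\blacksquare$$

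## 3. Proof of Theorem A

Define $\varphi(1)=1$ and $\varphi(s)=\sqrt{2s-2}$ for $s\ge2$. Then $\varphi(s)\ge\sqrt s$.

**Lemma 2.** *If positive integers $s,s_1,\dots,s_c$ satisfy (2), then $\Phi:=\sum_i\varphi(s_i)\ge\sqrt2\,\varphi(s)$.*

*Proof.* For $s=1$, the inequality $\sum s_i\ge2$ gives $\Phi\ge\sqrt2$.

For $s\ge2$ we must show that $\Phi^2\ge4s-4$. Write
$$\Phi^2=\sum_i(2s_i-2)+R,\qquad R=\#\{i:s_i=1\}+2\sum_{i<j}\varphi(s_i)\varphi(s_j).$$
By (2), the first sum is at least $4s-4c$. So it suffices to have $R\ge4(c-1)$.

- For $c=1$ this is trivial.
- For $c\ge4$ it follows from $R\ge c(c-1)$.
- For $c=3$, according as three, two, one or none of the $s_i$ equal $1$, the number $R$ is at least $9$, $4+4\sqrt2$, $5+4\sqrt2$ or $12$. Each exceeds $8$.
- For $c=2$, we have $R\ge4$ unless $\{s_1,s_2\}=\{1,2\}$.

In the remaining case, (2) forces $s=2$, and $\Phi=1+\sqrt2>2$. $\blacksquare$

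By (1), $h(2,s)\ge s/2+1$. Then (2) and (3) give
$$h(3,s)\ge1+\sum_i(s_i/2+1)\ge s+1+c/2,$$
so $h(3,s)\ge s+2$. Applying them once more gives
$$h(4,s)\ge1+\sum_i(s_i+2)\ge2s+2\ge4\varphi(s).$$
The last inequality is an equality for $s=1$, and is equivalent to $(s-3)^2\ge0$ for $s\ge2$.

We claim that $h(g,s)\ge2^{g/2}\varphi(s)$ for all $g\ge4$ and $s\ge1$. We have just proved this for $g=4$. If it holds for $g-1$, Proposition 1 and Lemma 2 give
$$h(g,s)\ge2^{(g-1)/2}\sum_i\varphi(s_i)\ge2^{g/2}\varphi(s).$$
This proves Theorem A for $g\ge4$. For $g=2,3$, every curve generates the simple variety $A$, so its genus is at least $g\ge2^{g/2}$. $\blacksquare$

## 4. Turning arbitrary points into general points

We use three published results.

**(M) Mumford's theorem** ([Mu1], in its standard form for arbitrary dimension). Let $X$ be smooth and projective, $V$ smooth, and $f_j:V\to X$ finitely many morphisms. If $\sum c_j[f_j(v)]=0$ in $CH_0(X)$ for all $v\in V$, then $\sum c_jf_j^*\omega=0$ for every holomorphic form $\omega$ on $X$.

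**(AS) Mixed Ax–Schanuel** (Gao [Ga2], extending Mok–Pila–Tsimerman). Let $\pi:\mathbb H_g\times(\mathbb C^g)^m\to\mathcal X_g^m$ be the uniformization. Let $Y$ be an irreducible algebraic subvariety of the source, and $Z$ an algebraic subvariety of the target. Let $U\subset Y\cap\pi^{-1}(Z)$ be an irreducible analytic germ. If $\pi(U)$ lies in no proper weakly special subvariety, then
$$\dim U\le\dim Z-\operatorname{codim}Y.$$

**(WS) Weakly special subvarieties** ([Mo], [Ga1]). A weakly special subvariety of $\mathcal X_g^m$ projects onto a weakly special subvariety of $\mathcal A_g$. The only positive-dimensional weakly special subvariety of $\mathcal A_g$ through a Hodge generic point is $\mathcal A_g$. A weakly special subvariety of $\mathcal X_g^m$ dominating $\mathcal A_g$ is, after finite base change, a torsion translate of an abelian subscheme.

An integer $r\times n$ matrix $\Lambda$ defines a homomorphism $A^n\to A^r$ for every abelian variety $A$.

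**Proposition 3.** *Let $A$ be generic of dimension $g$, and let $b_1,\dots,b_n\in A$ be any linearly independent points. Suppose that*
$$\sum_jc_j[\Lambda_j(b)]=0\quad\text{in }CH_0(A^r).$$
*Fix $1\le k<g$ and $1\le m\le n$. Put $N=\binom{g-k+1}2$ and $B=(\mathbb C/\mathbb Z[\mathrm i])^k$. Then there are a smooth irreducible variety $V$ and a morphism $y=(y_1,\dots,y_n):V\to B^n$ such that:*

1. *$\sum_jc_j[\Lambda_j(y(v))]=0$ in $CH_0(B^r)$ for every $v\in V$;*
2. *the image of $(y_1,\dots,y_m):V\to B^m$ has dimension $\min(N,mk)$.*

*Proof.* **Spreading out.** The points and the rational equivalence are defined over a finitely generated extension of $\overline{\mathbb Q}(\mathcal A_g)$. Spread them out over a variety smooth over $\mathcal A_g$, so that the relation holds in every fibre. The original data correspond to a complex point $s_0$. Cutting by hypersurfaces through $s_0$ and shrinking, we obtain a complex variety $S\ni s_0$ that is étale over $\mathcal A_g$.

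Identify a neighbourhood of $s_0$ with a neighbourhood of a period matrix $\tau_0\in\mathbb H_g$. There the sections $b_a$ lift to holomorphic functions $z_a(\tau)\in\mathbb C^g$. Let $Z\subset\mathcal X_g^m$ be the Zariski closure of the image of $S$ under $(b_1,\dots,b_m)$. Then $\dim Z=\binom{g+1}2$.

**A family of projections.** An element $\gamma=\left(\begin{smallmatrix}*&*\\C&D\end{smallmatrix}\right)$ of $\mathrm{Sp}_{2g}(\mathbb R)$ acts by
$$(\tau,z)\mapsto(\gamma\tau,\ J(\gamma,\tau)z),\qquad J(\gamma,\tau)=\bigl((C\tau+D)^{\mathsf T}\bigr)^{-1}.$$
Choose $\gamma_0$ with $\gamma_0\tau_0=\mathrm iI_g$. For $\gamma$ near $\gamma_0$ and $\sigma$ in a small ball $\Omega\subset\mathbb H_{g-k}$ around $\mathrm iI_{g-k}$, put
$$\tau=\gamma^{-1}\operatorname{diag}(\mathrm iI_k,\sigma),\qquad
F_\gamma(\sigma)=\bigl(\operatorname{pr}J(\gamma,\tau)z_a(\tau)\bigr)_{a\le m}\in\mathbb C^{mk}.$$
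Here $\operatorname{pr}$ is the projection onto the first $k$ coordinates. Note that $\dim\Omega=N$.

**The map $F_{\gamma_0}$ has rank $\min(N,mk)$ at some point.** The fibres of a holomorphic map of generic rank $\nu$ on $\Omega$ have dimension at least $N-\nu$ at each of their points. So it suffices to show that the fibre through $\mathrm iI_{g-k}$ has local dimension at most $\max(0,N-mk)$.

Take a positive-dimensional irreducible germ of that fibre. Embed it by
$$\sigma\mapsto(\tau,z_1(\tau),\dots,z_m(\tau)),$$
and call its image $U$. Then $U\subset\pi^{-1}(Z)$.

Also $U$ lies in an algebraic subvariety $Y$ of codimension $\binom{g+1}2-N+mk$. After applying $\gamma_0$, this subvariety is defined by requiring the period matrix to have the form $\operatorname{diag}(\mathrm iI_k,\sigma)$ and by fixing the first $k$ coordinates of each of the $m$ vectors.

Let $W$ be a weakly special subvariety containing $\pi(U)$. Its projection to $\mathcal A_g$ has positive dimension and contains $[A]$. By (WS), $W$ dominates $\mathcal A_g$. If $W$ were proper, (WS) would put $(b_1,\dots,b_m)$ in a torsion translate of a proper abelian subvariety of $A^m$. Since $\operatorname{End}A=\mathbb Z$, this contradicts linear independence.

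Therefore (AS) applies and gives $\dim U\le N-mk$, as required.

**Passing to a rational $\gamma$.** Having maximal rank at a given point is an open condition on $\gamma$, and $\mathrm{Sp}_{2g}(\mathbb Q)$ is dense in $\mathrm{Sp}_{2g}(\mathbb R)$. Choose a rational $\gamma$ for which $F_\gamma$ has rank $\min(N,mk)$ somewhere.

The map $\sigma\mapsto\gamma^{-1}\operatorname{diag}(\mathrm iI_k,\sigma)$ descends to a morphism $\mathcal A'\to\mathcal A_g$, where $\mathcal A'$ is a finite level cover of $\mathcal A_{g-k}$. A fixed positive integer multiple of $J(\gamma,\tau)$ defines an isogeny from the pulled-back family to the product of $B$ with the universal family over $\mathcal A'$.

Let $V$ be the connected component of $S\times_{\mathcal A_g}\mathcal A'$ containing the image of $\Omega$. It is smooth. Compose the sections $b_a$ with the isogeny and project to $B$, obtaining morphisms $y_a:V\to B$.

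Pushing forward the relation in each fibre proves assertion 1. On $\Omega$, the map $(y_1,\dots,y_m)$ lifts to a nonzero multiple of $F_\gamma$, which proves assertion 2. $\blacksquare$

## 5. Exterior products and gonality

Let $dz_1,\dots,dz_k$ be the standard one-forms on $B$.

### Proof of Theorem B

Suppose the exterior product vanishes. After pushing forward by multiplication by a positive integer, we may assume that the $x_i$ generate a free group. Let $b_1,\dots,b_n$ be a basis, and write $x_i=\lambda_i(b)$.

Apply Proposition 3 with $m=n$. Since $nk\le N$, the map $y:V\to B^n$ is dominant, and
$$\langle\lambda_1(y(v))\rangle\times\dots\times\langle\lambda_r(y(v))\rangle=0\qquad\text{for all }v\in V.$$

Let $\kappa(i)\in\{1,\dots,k\}$ label the sublist containing $x_i$. Apply (M) to the form
$$\omega=\bigwedge_{i=1}^r\operatorname{pr}_i^*dz_{\kappa(i)}\quad\text{on }B^r.$$
When the exterior product is expanded, every term with a factor $[0]$ pulls $\omega$ back to zero. Only one term remains, so
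$$y^*\Bigl(\bigwedge_{i=1}^r\lambda_i^*dz_{\kappa(i)}\Bigr)=0.$$
The vectors $\lambda_i$ with a given label are linearly independent. Hence the invariant one-forms $\lambda_i^*dz_{\kappa(i)}$ on $B^n$ are linearly independent, and their wedge product vanishes nowhere. This contradicts the dominance of $y$.

For the last assertion, suppose $\langle x\rangle^{*k}=0$ with $x$ nontorsion. Apply Proposition 3 with $n=m=r=1$ and $b_1=x$. The map $y:V\to B$ is dominant. For $\omega=dz_1\wedge\dots\wedge dz_k$, (M) gives
$$0=\sum_{j=0}^k(-1)^{k-j}\binom kj\,j^k\,y^*\omega=k!\,y^*\omega,$$
a contradiction. $\blacksquare$

### Proof of Theorem C

Put $N=\binom{g-1}2$. The hypothesis says that $2d-2<N$.

Fix an effective cycle $\sum_{i=1}^d[x_i']$. After a translation we may assume that $\sum x_i'=0$ in $A$. Suppose that $\sum_{i=1}^d[x_i]$ has the same class. Then $\sum x_i$ is torsion. So the $2d$ points span a subspace $H\subset A(\mathbb C)\otimes\mathbb Q$ of dimension $n\le2d-2$. We claim that
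$$Q:=\sum_i x_i^2-\sum_i(x_i')^2=0\quad\text{in }\operatorname{Sym}^2H.\tag{8}$$

Suppose not. Choose points $b_1,\dots,b_n\in A$ giving a basis of $H$ in which
$$Q=\sum_{a=1}^mq_ab_a^2,\qquad 1\le m\le n,\quad q_a\neq0.$$
Rescale the basis so that the $x_i$ and $x_i'$ have integer coordinate vectors $\lambda_i$ and $\lambda_i'$. After multiplying all points by a positive integer to remove torsion, we have
$$\sum_i[\lambda_i(b)]-\sum_i[\lambda_i'(b)]=0\quad\text{in }CH_0(A).$$

Apply Proposition 3 with $k=2$, and apply (M) to $\omega=dz_1\wedge dz_2$. Since
$$\lambda(y)^*\omega=\sum_{a,a'}\lambda_a\lambda_{a'}\,y_a^*dz_1\wedge y_{a'}^*dz_2,$$
we obtain
$$\sum_{a=1}^mq_a\,y_a^*\omega=0.$$
Thus the image of $V$ in $B^m$ is isotropic for the symplectic form $\sum q_a\operatorname{pr}_a^*\omega$. Its dimension is therefore at most $m$. Proposition 3 gives $\min(N,2m)\le m$, so $N\le m\le2d-2$. This contradiction proves (8).

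Let $f:H\to\mathbb Q$ be a linear form vanishing on all the $x_i'$. By (8), $\sum f(x_i)^2=0$, so $f$ vanishes on all the $x_i$. Hence every $x_i$ lies in the rational span of the $x_i'$. Only countably many points of $A$ have this property, which proves the first assertion.

A curve on $A$ whose normalization has a degree $d$ map to $\mathbb P^1$ gives uncountably many rationally equivalent effective cycles of degree $d$. So does a dominant rational map $A\dashrightarrow\mathbb P^g$ of degree $d$. The two lower bounds follow. $\blacksquare$

## 6. What remains open

The least genus of a curve on a very general abelian $g$-fold now lies between $2^{g/2}$ and $1+(g-1)g!/2$. This determines its logarithm up to a factor $O(\log g)$. I do not know whether the true growth is factorial, or whether the gonality also grows exponentially.

Theorem B removes genericity from the points by assuming it for the variety. It therefore complements Kerr's theorems for varieties over $\overline{\mathbb Q}$ and does not contain them.
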